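# On the global continuation past blowup of small data solutions to the 3-D variational wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation $\partial_t^2u-c(u)\operatorname{div}(c(u)\nabla u)=0$, with $c'(0)\neq0$, and small compactly supported data of Gevrey class 2. No symmetry or nondegeneracy is assumed. In three space dimensions the gradient of every nontrivial solution blows up. We prove that the solution nevertheless continues for all time as a Hölder continuous weak solution which conserves energy and decays. It is smooth outside the image of a smooth hypersurface. In two space dimensions, for data of size $\varepsilon$, we continue the solution up to time $\varepsilon^{-2-\delta}$, far beyond the blowup time. An explicit growing mode indicates that Gevrey order 2 is the natural limit for such results.

## §1. Introduction and main results

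We study the Cauchy problem for the variational wave equation
$$\partial_t^2u-c(u)\operatorname{div}\big(c(u)\nabla u\big)=0,\qquad (u,\partial_tu)|_{t=0}=(\varepsilon u_0,\varepsilon u_1),\tag{1.1}$$
in $d=3$ and $d=2$ space dimensions. The speed $c$ is real analytic near $0$, with $c(0)=1$ and $c'(0)\ne0$, and $\varepsilon>0$ is small.

Equation (1.1) is the Euler–Lagrange equation of $\frac12\iint(u_t^2-c(u)^2|\nabla u|^2)$ and models orientation waves in nematic liquid crystals [15]. For the related 2-D pressure-gradient equation, Ding, Witt and Yin [9] determined the lifespan of generic small solutions and showed that the gradient becomes infinite while the solution stays continuous. They also pointed to (1.1), for which weak solutions are well understood in one space dimension. We address the question that their blowup result leads to: in several dimensions, does the solution of (1.1) exist after its gradient has become infinite, and for how long?

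Put $w=\int_0^uc$ and $n(w)=c(u)^{-2}$. Then $n(0)=1$, $n'(0)\neq0$, and the equation becomes
$$\mathcal N(w)\equiv n(w)w_{tt}+\tfrac12n'(w)w_t^2-\Delta w=0.\tag{1.2}$$

A *conservative solution* of (1.1) is a continuous function $u\in H^1_{\rm loc}$ which is smooth near $t=0$, takes the data, and satisfies
$$\iint\big(u_t\zeta_t-c\nabla u\cdot\nabla(c\zeta)\big)\,dt\,dx=0,\qquad \partial_t\,\tfrac12\big(u_t^2+c^2|\nabla u|^2\big)=\operatorname{div}(c^2u_t\nabla u).\tag{1.3}$$
The first identity is required for all test functions $\zeta$, the second in the sense of distributions.

We assume throughout that, for some $M,K>0$,
$$\operatorname{supp}u_j\subset B(0,M),\qquad|\partial^\alpha u_j|\le K^{|\alpha|+1}|\alpha|!^2\quad(j=0,1).\tag{1.4}$$

**Theorem 1.1.** *Let $d=3$. For all sufficiently small $\varepsilon$, problem (1.1) has a conservative solution on $[0,\infty)\times\mathbb R^3$ with the following properties.*

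1. *$u\in C^{1/2}_{\rm loc}$, $u=0$ for $|x|\ge t+M$, and $|u|\le C\varepsilon(1+t)^{-1/3}$. For almost every $t$, the total energy equals the initial energy.*
2. *$u$ is $C^\infty$ outside a closed set $\Sigma$ of measure zero, and $\partial_tu$ is unbounded near each point of $\Sigma$.*
3. *If $(u_0,u_1)\not\equiv0$, then $\Sigma$ contains points with arbitrarily large $t$.*

**Remark 1.1.** The data (1.4) are dense in $C_0^\infty$. We need no condition on their radiation field, such as the nondegeneracy assumption (1.11) of [9].

**Remark 1.2.** The Gevrey hypothesis reflects an instability which is absent in one dimension. Take $n(w)=1+w$, that is, $c(u)=(1+\frac32u)^{-1/3}$. The travelling cusp $w=-y^2$, where $y^3=3(t-x_1)$ and $|y|<1$, solves (1.2). Direct substitution shows that the linearization of (1.2) at this cusp has the solutions
$$y^{-1}\exp\Big(\gamma t+ikx_2+\gamma\big(y-\tfrac13y^3\big)-\tfrac12\gamma^2y^2\Big),\qquad\gamma^4+\gamma^2=k^2 .$$
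Their pole is that of $w_t=-2/y$ and represents a displacement of the cusp. They are concentrated in $|y|\lesssim1/\gamma$ and grow at the rate $\gamma\sim|k|^{1/2}$. Gevrey order 2 is exactly what compensates for this growth. We do not prove a nonlinear ill-posedness theorem.

The singularities are resolved by writing $t=\phi(s,x)$, where the surfaces $s=\text{const}$ are characteristic. In the variables $(s,x)$ we shall solve the *blowup system*
$$\begin{gathered}\phi_s=q^2,\qquad w_s=qp,\qquad|\nabla\phi|^2=n(w),\\ 4\nabla\phi\cdot\nabla q=n'(w)p,\qquad2\nabla\phi\cdot\nabla p+p\Delta\phi=q\Delta w .\end{gathered}\tag{1.5}$$

**Theorem 1.2.** *In the situation of Theorem 1.1, there is a $C^\infty$ solution of (1.5) on an open set $\mathcal W$ which contains, for every $s>0$, all $(s,x)$ with $|x|$ large. It has the following properties.*

1. *The solution of (1.2) takes the value $w(s,x)$ at the point $(\phi(s,x),x)$.*
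2. *The set $\{q=0\}$ is a smooth hypersurface on which $p\ne0$, and $\Sigma$ is its image.*
3. *For each $s>0$ and $\omega\in\mathbb S^2$ there are numbers $P_\infty$, $q_\infty$ such that, as $r\to\infty$,*
$$r\,p(s,r\omega)\to P_\infty,\qquad q(s,r\omega)-\tfrac14n'(0)P_\infty\log r\to q_\infty .$$

**Remark 1.3.** The limiting law in (3), with $rp$ constant and $q$ affine in $\log r$, is the Lagrangian form of the conservative flow of the Hunter–Saxton equation [15, 17].

**Theorem 1.3.** *Let $d=2$. There is $\delta>0$ such that, for small $\varepsilon$, problem (1.1) has a conservative solution on $[0,\varepsilon^{-2-\delta}]\times\mathbb R^2$. It lies in $C^{1/2}_{\rm loc}$ and has property (2) of Theorem 1.1. If $(u_0,u_1)\not\equiv0$, then $\Sigma$ contains a point with $t\le C\varepsilon^{-2}$.*

**Remark 1.4.** We do not treat uniqueness, or global existence for $d=2$. The method does not apply to the pressure-gradient equation, whose singularities become shocks.

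In one dimension, singularity formation for (1.1) was proved by Glassey, Hunter and Zheng [12]. Global weak solutions were constructed by Zhang and Zheng [21], and global conservative solutions by Bressan and Zheng [7] and by Holden and Raynaud [13]. Uniqueness and the generic structure of the singularities are studied in [4–6]. In several dimensions there are formal asymptotics [1] and results under spherical symmetry [10]. Without symmetry, we know of no earlier continuation of solutions of (1.1) past blowup, even for a short time.

For equations which form shocks, Christodoulou [8] continued irrotational flows locally past blowup. Ginsberg and Rodnianski [11] obtained global solutions from data which already contain shocks. The small solutions of $u_{tt}=c(u)^2\Delta u$ in $\mathbb R^3$ are also global, but they remain smooth [3, 20].

Our proof uses several known ideas. The passage to a blowup system follows Alinhac [2] and [9]. The continuation through the zeros of the Jacobian follows the one-dimensional construction of [7], and the square root of the Jacobian is known to linearize the Hunter–Saxton equation [17].

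Two points are new. First, (1.5) is a symmetric hyperbolic system for $(p,\nabla w)$ which does not degenerate at $q=0$. Its coupling to $(q,\nabla\phi)$ loses one derivative but gains one integration, so it can be solved in Gevrey class 2 with weights in the manner of Leray and Ohya [18]. Second, we alternate between this system, used in a zone around the light cone, and a Gevrey version of the almost global existence theorem of John and Klainerman [16], used inside that zone. At each step the zone is widened. All losses are polynomial in the bounds from the previous step, and they are absorbed by the decay.

In §2 we prove the estimate inside the light cone. The blowup system is solved in §3. Theorems 1.1 and 1.2 are proved in §4, and Theorem 1.3 in §5.

**Notation.** After a scaling and a time translation, the data are given at $t=3$ and supported in $|x|\le1$. We write $r=|x|$, $\omega=x/r$ and $\sigma=t-r$, so that the solution will vanish for $\sigma\le2$. The letter $Z$ denotes any of the fields
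$$t\partial_t+x\cdot\nabla,\qquad x_j\partial_t+t\partial_j,\qquad x_i\partial_j-x_j\partial_i,$$
and $Z^I$ is a word of length $|I|$ in them. The symbol $\partial$ stands for the space-time gradient. Constants $C$ depend only on $c,u_0,u_1$. All cutoff functions are of Gevrey class 2.

## §2. Estimates inside the light cone

For $B\ge2$ we write $f\in\mathcal G(B)$ if $|\partial^\alpha f|\le B^{|\alpha|+1}|\alpha|!^2$ for all $\alpha$. The following closure properties are classical. We need the fact that they lose only a power of $B$.

**Lemma 2.1.** *The following functions belong to $\mathcal G(B^C)$.*

(i) *Sums, products, derivatives and compositions of functions in $\mathcal G(B)$, and the inverse of a diffeomorphism in $\mathcal G(B)$ with Jacobian at least $1/B$.*

(ii) *A smooth solution of $\partial_\tau f=H(\tau,y,f,\partial_yf)$ with $H\in\mathcal G(B)$, at all points where its pure $y$-derivatives obey the bounds of $\mathcal G(B)$.*

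*Moreover, up to replacing $B$ by $B^C$, the class is unchanged if $\partial^\alpha$ is replaced by words in uniformly analytic vector fields which span the tangent space uniformly.*

*Proof.* The derivatives of order $k$ of the resulting function at a point depend only on Taylor polynomials of order $k+1$ of the given functions. We have $j!\le2(k+1)^{j-2}$ for $2\le j\le k+1$. Hence these polynomials, together with their first two derivatives, are bounded by $B^C$ on a complex ball of radius $B^{-C}/(k+1)$.

Apply the holomorphic version of each assertion to the polynomials. For (ii) this is the Cauchy–Kovalevskaya theorem, after subtracting the affine part of the solution and rescaling the ball to unit size. The result is holomorphic and bounded by $B^C$ on a ball of radius $B^{-C}/(k+1)$. Cauchy's inequality gives the bound $B^{C(k+1)}k!^2$.

The same argument bounds words in analytic vector fields. Conversely, words are the derivatives at the origin in coordinates given by composing the flows of the fields. ∎

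We use these classes in the coordinates $(\log r,\log\sigma,\omega)$ on $\{t/2\le r<t\}$, where the last assertion applies to the fields $Z$. Later we also use the coordinates $(\log r,\log s,\omega)$. Once $B$ is fixed, $\mathcal G$ means $\mathcal G(B^C)$, and $f\in h\mathcal G$ means $f/h\in\mathcal G$.

For $0<\rho\le1$ put $a_k=\rho^k/k!^2$. Then $\binom kja_k=\binom kj^{-1}a_ja_{k-j}$, and $\binom kj\ge2^{j-1}k/j$ for $1\le j\le k/2$. Therefore, for fixed $m$,
$$\begin{aligned}\tbinom kja_k&\le C\rho^{-m}a_{j+m}a_{k-j}&&(0\le j\le k/2),\\ \tbinom kja_k&\le C\rho^{-m-1}k\,a_{j+m}a_{k-j+1}&&(1\le j\le k/2).\end{aligned}\tag{2.1}$$
In Leibniz's formula we can thus estimate the factor with fewer derivatives in $L^\infty$. The commutator with a first order operator costs one factor $k$.

For $f$ supported in $\sigma\ge1$ we have the standard inequalities (see [14, Chapter 6] and [19])
$$\begin{gathered}|\partial f|\le C\sigma^{-1}\sum|Zf|,\qquad\|\sigma^{-1}f\|_{L^2}\le2\|\nabla f\|_{L^2},\\ |\sigma^{-j}f|\le Ct^{-(d-1)/2}\sigma^{-1/2}\sum_{|I|\le2}\|\sigma^{-j}Z^If\|_{L^2}\qquad(j=0,1).\end{gathered}\tag{2.2}$$
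The last one is Sobolev's inequality on boxes of radial size $\sigma$ and transverse size $t$. In particular,
$$\|\partial Z^Iw\|_{L^2}\le B^{|I|+1}|I|!^2\ \text{ for all }I\quad\Longrightarrow\quad w\in t^{-(d-1)/2}\sigma^{1/2}\mathcal G\ \text{ in }r\ge t/2.\tag{2.3}$$

Set
$$\|f\|_\rho=\sum_ka_k\max_{|I|\le k}\|Z^If(t,\cdot)\|_{L^2},\qquad\mathcal E_\rho(t)=\sum_ka_k\max_{|I|\le k}\|\partial Z^Iw(t,\cdot)\|_{L^2}.$$

**Lemma 2.2.** *There is $\varepsilon_*>0$ with the following property. Let $1\le S\le t_1<t_2$. Put $\ell=1+\log t_2$ if $d=3$, and $\ell=t_2^{1/2}$ if $d=2$. Consider $\mathcal N(w)=F$, where $F$ and the data at $t=t_1$ are smooth and supported in $\sigma\ge S$. Suppose that*
$$E\equiv\mathcal E_{\rho_0}(t_1)+\int_{t_1}^{t_2}\|F\|_{\rho_0}\,dt\le\varepsilon_*\rho_0^3S^{1/2}/\ell .$$
*Then a smooth solution exists on $[t_1,t_2]$. It is supported in $\sigma\ge S$ and satisfies $\mathcal E_{\rho_0/2}\le CE$.*

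*Proof.* By local existence and finite propagation speed, it suffices to prove the bound for a smooth solution. Let $\rho(t)\in[\rho_0/2,\rho_0]$ and put
$$e_k=\max_{|I|\le k}\Big(\int n(w)|\partial_tZ^Iw|^2+|\nabla Z^Iw|^2\Big)^{1/2},\qquad\mathcal E=\sum a_ke_k,\qquad\mathcal E'=\sum(k+1)a_ke_k .$$
We may truncate all sums at an arbitrary large order, since the estimates below close for the truncated sums. Assume that $\mathcal E\le C_1E$.

Let $\|f\|_\rho^*$ be defined like $\|f\|_\rho$, with $\sigma^{-1}Z^If$ in place of $Z^If$. We have $\sigma^{1/2}t^{-(d-1)/2}\le S^{-1/2}\ell$. So (2.1) and (2.2) give $\|w\|^*_\rho\le C\mathcal E$ and
$$\|fg\|_\rho\le C\rho^{-2}S^{-1/2}\ell\,\|f\|^*_\rho\|g\|_\rho,\qquad\|fg\|^*_\rho\le C\rho^{-2}S^{-1/2}\ell\,\|f\|^*_\rho\|g\|^*_\rho .$$
If $\varepsilon_*$ is small, we can sum the power series of $n$ and $n'$. This yields
$$\|n(w)-1\|_\rho^*\le C\mathcal E,\qquad\|n'(w)w_t^2\|_\rho\le C\rho^{-2}S^{-1/2}t^{-(d-1)/2}\mathcal E^2 .$$

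Write the equation as $\Box w+h^{\alpha\beta}\partial_\alpha\partial_\beta w=G$. Here $h^{00}=n(w)-1$ is the only nonzero component of $h$, and $G=F-\frac12n'(w)w_t^2$. The commutators $[Z,\partial]$ and $[Z,\Box]$ are constant multiples of derivatives and of $\Box$, respectively. Hence
$$(n(w)\partial_t^2-\Delta)Z^Iw=G_I-\sum_{J\ne\emptyset}h_J^{\alpha\beta}\partial_\alpha\partial_\beta Z^{J'}w .$$
The sum runs over the splittings of $I$ into complementary subwords $J,J'$. The functions $G_I$ and $h_J$ are obtained from $G$ and $h$ by applying words in operators of the form $Z+{}$constant matrix. Since $\binom kja_k\le a_ja_{k-j}$, the constant matrices change the weighted sums only by a bounded factor.

By (2.2), each term of the sum is at most $C\sigma^{-1}|h_J|\max_{|L|\le|J'|+1}|\partial Z^Lw|$. Estimate the factor with fewer derivatives in $L^\infty$ and use (2.1). The energy inequality gives
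$$\frac{d\mathcal E}{dt}\le\frac{\dot\rho}{\rho}(\mathcal E'-\mathcal E)+\kappa\mathcal E'+C\|F\|_{\rho_0},\qquad\kappa=CC_1E\rho_0^{-3}S^{-1/2}t^{-(d-1)/2}.$$
Choose $\dot\rho=-\kappa\rho$ with $\rho(t_1)=\rho_0$. For small $\varepsilon_*$ we have $\int\kappa\,dt\le\log2$. Thus $\rho\ge\rho_0/2$, and $\mathcal E\le C_2E$ with $C_2$ independent of $C_1$. Taking $C_1=2C_2$ closes the argument. ∎

## §3. The blowup system

### (A) Derivation, and passage to weak solutions

Let $w$ be a smooth function of $(t,x)$. Let $t=\phi(s,x)$ satisfy $|\nabla\phi|^2=n(w)$ and $\phi_s>0$. In the variables $(s,x)$, the original derivatives are $D_t=\phi_s^{-1}\partial_s$ and $D=\nabla-\nabla\phi\,D_t$. The terms with $D_t^2w$ cancel in (1.2), and
$$\mathcal N(w)=\tfrac12n'(w)(D_tw)^2+2\nabla\phi\cdot\nabla D_tw+\Delta\phi\,D_tw-\Delta w .$$
Put $q=\phi_s^{1/2}$ and $p=w_s/q$, so that $D_tw=p/q$. The $s$-derivative of $|\nabla\phi|^2=n(w)$ is the fourth equation of (1.5). It cancels the term $\frac12n'(D_tw)^2$ and leaves
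$$\mathcal N(w)=q^{-1}\big(2\nabla\phi\cdot\nabla p+p\Delta\phi-q\Delta w\big).$$
So (1.2) and (1.5) are equivalent where $q\neq0$.

The last two equations of (1.5) form a linear homogeneous system of ordinary differential equations for $(q,p)$ along the integral curves of $\nabla\phi$. Hence the property $(q,p)\ne(0,0)$ propagates along these curves. From now on we write $\xi=\nabla\phi$ and $v=\nabla w$.

**Lemma 3.1.** *Consider a smooth solution of (1.5) on $[s_1,s_2]\times O$, with $w$ small and $(q,p)\ne(0,0)$. Then $\{q=0\}$ is a smooth hypersurface. On $\{\phi(s_1,x)<t<\phi(s_2,x)\}$, $w$ defines a function of $(t,x)$ of class $C^{1/2}_{\rm loc}\cap H^1_{\rm loc}$, and the corresponding $u$ satisfies (1.3). This function is smooth outside the image of $\{q=0\}$, and $u_t$ is unbounded near each point of that image.*

*Proof.* At a zero of $q$ we have $4\xi\cdot\nabla q=n'(w)p\neq0$. So $\{q=0\}$ is a smooth hypersurface, and both it and its image have measure zero. By the Cauchy–Schwarz inequality,
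$$|w(s,x)-w(s',x)|\le C|\phi(s,x)-\phi(s',x)|^{1/2}.$$
Thus $w$ is a function of $(t,x)$. It is of class $C^{1/2}$, because $w$ and $\phi$ are Lipschitz in $x$ at fixed $s$.

Regard a test function $\zeta(t,x)$ as a function of $(s,x)$. Then
$$dt\,dx=q^2\,ds\,dx,\qquad q^2D_t\zeta=\zeta_s,\qquad q^2D\zeta=q^2\nabla\zeta-\xi\zeta_s .$$
We also have $\xi_s=2q\nabla q$ and $v_s=\nabla(qp)$. Integration by parts shows that the weak derivatives of $w$ are $D_tw=p/q$ and $Dw=v-\xi p/q$. They are locally square integrable. The assertions on smoothness and on $u_t$ follow.

Since $|\xi|^2=n$, and since $\{q=0\}$ is a null set,
$$\begin{aligned}&\iint\big(Dw\cdot D\zeta-nD_tw\,D_t\zeta-\tfrac12n'(D_tw)^2\zeta\big)\,dt\,dx\\&\quad=\iint\big(q^2v\cdot\nabla\zeta-\xi\cdot v\,\zeta_s-qp\,\xi\cdot\nabla\zeta-\tfrac12n'p^2\zeta\big)\,ds\,dx\\&\quad=\iint\zeta\Big[q\big(2\xi\cdot\nabla p+p\operatorname{div}\xi-q\operatorname{div}v\big)+p\big(2\xi\cdot\nabla q-\tfrac12n'p\big)\Big]ds\,dx=0 .\end{aligned}$$
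By approximation we may replace $\zeta$ by $c(u)\zeta$. This gives the first identity in (1.3).

The energy density is $e=\frac12(n(D_tw)^2+|Dw|^2)$. In the same way,
$$\iint\big(eD_t\zeta-D_tw\,Dw\cdot D\zeta\big)\,dt\,dx=\iint\big(\tfrac12|v|^2\zeta_s+(p^2\xi-qp\,v)\cdot\nabla\zeta\big)\,ds\,dx .$$
This vanishes, because $\operatorname{div}(p^2\xi)=qp\operatorname{div}v$ and $\frac12\partial_s|v|^2=v\cdot\nabla(qp)$. ∎

### (B) A first order form

A solution of (1.5) satisfies
$$\begin{gathered}2\xi\cdot\nabla p+p\operatorname{div}\xi=q\operatorname{div}v,\qquad v_s=\nabla(qp),\qquad w_s=qp,\\ 4\xi\cdot\nabla q=n'(w)p,\qquad2\xi\cdot\nabla\xi+r^{-1}\big(|\xi|^2-n(w)\big)\omega=n'(w)v .\end{gathered}\tag{3.1}$$
The term containing $|\xi|^2-n$ vanishes on such solutions. It is inserted to remove a spurious growing mode.

Introduce $\tau=\log(rs)$, $z=\log s$, and
$$P=rp,\quad V=r^2v,\quad\psi=rw,\quad\eta=r(\xi-\omega),\quad\varphi=\phi-r-s .$$
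Then $r\partial_r=\partial_\tau$ and $s\partial_s=\partial_\tau+\partial_z$. The operator $\mathsf D=r\nabla=\omega\partial_\tau+\nabla_\omega$ contains no $z$-derivative. With $\eta_r=\omega\cdot\eta$ and $n_1(w)=(n(w)-1)/w$, system (3.1) becomes
$$\begin{aligned}2\partial_\tau P-(3-d)P&=r^{-1}\big[q(\mathsf D\cdot V-2\omega\cdot V)-2\eta\cdot\mathsf DP-P(\mathsf D\cdot\eta-3\eta_r)\big],\\(\partial_\tau+\partial_z)V&=s\,(q\mathsf DP+P\mathsf Dq-qP\omega),\\(\partial_\tau+\partial_z)\psi&=s\,qP,\\4(\partial_\tau+r^{-1}\eta\cdot\mathsf D)q&=n'(w)P,\\2(\partial_\tau+r^{-1}\eta\cdot\mathsf D)\eta&=n'(w)V+n_1(w)\psi\omega+r^{-1}(2\eta_r\eta-|\eta|^2\omega).\end{aligned}\tag{3.2}$$
We call a solution *trivial* where $w=0$, $q=1$, $p=0$ and $\varphi=0$.

### (C) Solution in the wave zone

Put $\lambda=e^{\tau/20}$. Given $B$, let $S=B^N$ and $R=S^{40}$, and define
$$\mathcal H=\{rs=R,\ 0<s\le16S\}.$$

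**Proposition 3.2.** *Suppose that a smooth solution of (1.5) is given near $\mathcal H$, that it is trivial for $s\le2$, and that its traces on $\mathcal H$ satisfy*
$$P,\ q-1\in s^{-1/2}\mathcal G,\qquad\psi,\ \varphi,\ V,\ \eta\in s^{1/2}\mathcal G .\tag{3.3}$$
*If $N$ is large, the solution continues smoothly from the side $rs\le R$ to $\{rs\ge R,\ s\le8S\}$. For $d=2$ this region is to be restricted to $rs\le8SB^2R$. The continuation is trivial for $s\le2$ and satisfies $w\in\lambda^{-14}\mathcal G$ and*
$$2\partial_\tau P-(3-d)P\in\lambda^{-3}\mathcal G,\qquad4\partial_\tau q-n'(0)P\in\lambda^{-2}\mathcal G .\tag{3.4}$$
*The constants do not depend on $N$.*

*Proof. Step 1: reduction.* Let $\tau_0=\log R$. For $\tau\ge\tau_0$ and $s\le16S$ we have $\lambda\ge S^2\ge s$ and $r^{-1}=s\lambda^{-20}$. Define
$$X=\big(\sqrt2\,\lambda^{-1}P,\ \lambda^{-11}V,\ \lambda^{-5}\psi\big),\qquad Y=\big(\lambda^{-2}(q-1),\ \lambda^{-15}\eta\big).$$
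Let $\mathsf Z_j$ run through $\partial_z$ and the rotations. Substituting in (3.2) and using $s\le\lambda$, we obtain
$$\begin{aligned}\partial_\tau X+\Pi\partial_zX+\Lambda X&=\lambda^{-1}\big(A^j\mathsf Z_jX+G^j\mathsf Z_jY+f\big),\\ \partial_\tau Y+\Lambda'Y&=\lambda^{-1}\big(b^j\mathsf Z_jY+h\big),\end{aligned}\tag{3.5}$$
where for the moment the sums also include $\mathsf Z_0=\partial_\tau$. The coefficients are as follows.

- $\Pi$ is the projection onto the components $V,\psi$.
- $\Lambda\ge-\frac{3-d}2$ and $\Lambda'\ge0$ are constant diagonal matrices.
- The remaining coefficients are analytic in $(\tau,z,\omega,X,Y)$, with uniform bounds for small $(X,Y)$. The functions $f,h$ vanish at $X=Y=0$.
- The $b^j$ are scalars. The $A^j$ are symmetric and depend on the unknowns only through $Y$.

The symmetry holds because the only off-diagonal derivative terms in $X$ are $\mathsf D\cdot X_2$ in the first equation and $\mathsf DX_1$ in the second. They have the same coefficient $2^{-1/2}s\lambda^{-10}q$.

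Multiply the right sides of (3.5), and the data for $(X,Y)$, by a cutoff in $z$ which equals $1$ for $s\le8S$ and $0$ for $s\ge16S$. Solve the second equation for $\partial_\tau Y$ and insert the result in the first. Then replace $X$ by $(I-\lambda^{-1}A^0)^{1/2}X$. Since $A^0$ depends only on $Y$, the derivatives of this matrix contribute only to $G^j$ and $f$.

We arrive at a system of the form (3.5) on $\mathbb R\times\mathbb S^{d-1}$ without $\mathsf Z_0$ on the right. Its coefficients are of Gevrey class 2 in the independent variables and analytic in the unknowns, with uniform bounds.

*Step 2: the Gevrey estimate.* Let $x_k=\max_{|I|\le k}\|\mathsf Z^IX\|_{L^2}$, and define $y_k$ in the same way from $Y$. Put
$$\mathcal F=\sum a_k\big(x_k+(k+1)y_k\big),\qquad\mathcal F'=\sum(k+1)a_k\big(x_k+(k+1)y_k\big).$$
By (3.3), we can choose $\rho_0=B^{-C}$ so that $\mathcal F(\tau_0)\le B^CS^{-2}\log S$. Let $\rho\in[\rho_0/2,\rho_0]$.

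By (2.1) and Sobolev's inequality, $\sum a_kx_k$ is an algebra norm up to a factor $C\rho^{-2}$. The norm with the extra weight $k+1$ obeys the corresponding product rule, with the weight falling on one factor only. As long as $\mathcal F\ll\rho^3$, we can therefore expand the coefficients in power series in $(X,Y)$.

Apply $\mathsf Z^I$ to (3.5) and use the symmetry of $A^j$ and $b^j$. The terms on the right contribute to $d\mathcal F/d\tau$ as follows, after removal of the factor $\lambda^{-1}$.

- The terms with $A^j$ and $b^j$ give derivatives of the coefficients and commutators. By (2.1), they cost at most one factor $k$ and contribute $C\rho^{-3}\mathcal F'$.
- The term $G^j\mathsf Z_jY$ contributes at most $C\sum a_ky_{k+1}=C\rho^{-1}\sum(k+1)^2a_{k+1}y_{k+1}\le C\rho^{-1}\mathcal F'$.
- The term $f$ contributes $C\mathcal F$.
- The term $h$ carries the weight $k+1$ and contributes $C\sum(k+1)a_k(x_k+y_k)\le C\mathcal F'$.

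The second and fourth bounds are where Gevrey order 2 is needed. Altogether,
$$\frac{d\mathcal F}{d\tau}\le\frac{\dot\rho}\rho(\mathcal F'-\mathcal F)+\frac{3-d}2\mathcal F+\kappa\mathcal F',\qquad\kappa=C\rho_0^{-3}\lambda^{-1}.$$
Choose $\dot\rho=-\kappa\rho$. For large $N$ we have $\int_{\tau_0}^\infty\kappa\,d\tau\le B^CS^{-2}\le\log2$. Hence $\rho\ge\rho_0/2$ and
$$\mathcal F\le2e^{(3-d)(\tau-\tau_0)/2}\mathcal F(\tau_0)\le B^CS^{-1}\ll\rho_0^3$$
in the stated range of $\tau$. This closes the estimate.

For existence, apply the spectral projections of $-\partial_z^2-\Delta_\omega$ onto bounded intervals to the data and to the right sides of (3.5). These projections are orthogonal and commute with every $\mathsf Z_j$. The resulting ordinary differential equations in $L^2$ obey the same estimate, with all sums convergent. A subsequence of their solutions converges to a smooth solution of (3.5).

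By Sobolev's inequality and Lemma 2.1(ii), we have $X,Y\in\mathcal G$, including $\tau$-derivatives. For $s\le8S$ the solution satisfies (3.2). There $w=s\lambda^{-20}\psi\in\lambda^{-14}\mathcal G$, and the first and fourth equations of (3.2) give (3.4).

*Step 3: return to (1.5).* By Step 1, $\mathcal H$ is noncharacteristic. So the new solution of (3.1) joins smoothly to the given one on the side $rs\le R$.

We have $\xi=\omega+O(\lambda^{-4}B^C)$. Hence every point is connected to that side by an integral curve of $\xi$ with $s$ fixed, and also by a line $x=\text{const}$. From (3.1) we obtain successively
$$\partial_s(v-\nabla w)=0,\qquad\big(\xi\cdot\nabla+r^{-1}\xi\cdot\omega\big)\big(|\xi|^2-n(w)\big)=0 .$$
Thus $v=\nabla w$ and $|\xi|^2=n(w)$.

The last equation of (3.1) now says that the contraction of the two-form $d_x\xi$ with $\xi$ is zero. So the Lie derivative of $d_x\xi$ along $\xi$ vanishes, and $d_x\xi=0$. Therefore the given $\phi$ continues with $\nabla\phi=\xi$. Next,
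$$\xi\cdot\nabla(\phi_s-q^2)=\tfrac12n'(w)(w_s-qp)=0,$$
so that (1.5) holds.

Finally, the first three equations of (3.2) form a linear homogeneous symmetric hyperbolic system for $X$. Its boundary matrix on $s=2$ is $\Pi\ge0$. Hence $X=0$ for $s\le2$. The remaining equations then show that the solution is trivial there. ∎

## §4. Proof of Theorems 1.1 and 1.2

Let $d=3$ and put
$$B_1=1/\varepsilon,\qquad B_{k+1}=B_k^{N_0},\qquad S_k=B_k^N,\qquad R_k=S_k^{40}.$$
Let $\mathcal H_k$ be the corresponding surfaces from §3(C). The constants $C$ below do not depend on $k$, $N_0$ or $N$. We first choose $N_0$ large, then $N$ large, and then $\varepsilon$ small. In particular, every power $B_k^C$ that occurs is much smaller than $S_k^{1/2}$, and $\log(16S_kR_{k+1})\le B_k$.

We prove the following statement by induction.

$(\mathrm I_k)$ *A conservative solution has been constructed for $3\le t\le2R_k$. It vanishes for $\sigma\le2$ and has the following two properties.*

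(a) *For $R_k/(20S_k)\le t\le2R_k$ there is a smooth function $w^\flat$, vanishing for $\sigma\le1$ and equal to $w$ for $\sigma\ge S_k/2$, such that $\|\partial Z^Iw^\flat\|_{L^2}\le B_k^{|I|+1}|I|!^2$.*

(b) *Near $\mathcal H_k$, the solution is represented by a smooth solution of (1.5) with $(q,p)\neq(0,0)$. This representation is trivial for $s\le2$, and its traces satisfy (3.3) with $\mathcal G=\mathcal G(B_k)$.*

### (A) Passing from $(t,x)$ to $(s,x)$

Suppose that $w$ is a smooth solution with $rw\in\sigma^{1/2}\mathcal G$. Prescribe $\varphi\in s^{1/2}\mathcal G$ on a part of a surface $rs=R$, with $s\ll r$. Assume that
$$|\varphi|+|\partial_z\varphi|+|rw|\ll s .\tag{4.1}$$
Solve $|\nabla\phi|^2=n(w(\phi,x))$ near the surface, with $\phi=r+s+\varphi$ on it and $\phi_r>0$. On the surface we then have
$$\begin{gathered}\eta_r=r\Big(\sqrt{n(w)-r^{-2}|\nabla_\omega\varphi|^2}-1\Big),\qquad\eta=\eta_r\omega+\nabla_\omega\varphi,\qquad q^2=1+\frac{\partial_z\varphi+\eta_r}s,\\ P=q\,rD_tw,\qquad V=r^2(Dw+\omega D_tw)+r\eta D_tw .\end{gathered}$$
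By (4.1), $q$ is close to $1$. So §3(A) provides a smooth solution of (1.5) near the surface.

The operators $\sigma D_t$ and $r(D+\omega D_t)$ are combinations, with analytic coefficients, of the derivatives in $(\log r,\log\sigma,\omega)$. Also $\log\sigma=z+\log(1+\varphi/s)$. Hence Lemma 2.1 shows that the traces satisfy (3.3).

### (B) The first step

Apply Lemma 2.1 to $w/\varepsilon$ at $t=3$. This gives $\mathcal E_{\rho_0}(3)\le C\varepsilon$ for a fixed $\rho_0>0$. Since $\varepsilon\log R_1\to0$, Lemma 2.2 with $S=1$ and $F=0$ gives a smooth solution up to $t=2R_1$, with
$$\|\partial Z^Iw\|_{L^2}\le\varepsilon\,C^{|I|+1}|I|!^2 .\tag{4.2}$$
Take $w^\flat=w$, and apply (A) on $\mathcal H_1$ with $\varphi=0$. Condition (4.1) follows from (2.2) and (4.2). This proves $(\mathrm I_1)$.

### (C) The wave zone

Assume $(\mathrm I_k)$, and write $B,S,R$ for $B_k,S_k,R_k$. Proposition 3.2 continues the solution of (1.5) to $\{rs\ge R,\ s\le8S\}$. By §3(A), the property $(q,p)\ne(0,0)$ is preserved.

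We claim that (3.3) holds throughout the part $\tau\le B$ of this region. Integrate (3.4) in $\tau$ and use $\lambda\ge S^2$. This gives first $P\in s^{-1/2}\mathcal G$ and then $q-1\in s^{-1/2}\mathcal G$. Next,
$$(\partial_\tau+\partial_z)\psi=sqP\in s^{1/2}\mathcal G,\qquad(\partial_\tau+\partial_z)\varphi=s(q^2-1)\in s^{1/2}\mathcal G .$$
Integration from $\mathcal H_k$ bounds the $(z,\omega)$-derivatives of $\psi$ and $\varphi$, and the equations then bound their $\tau$-derivatives. So $\psi,\varphi\in s^{1/2}\mathcal G$. Finally, $V=\mathsf D\psi-\psi\omega$ and $\eta=\mathsf D\varphi$. This proves the claim.

Put $t_1=R/(20S)$ and $t_2=2R_{k+1}$. In the region $\{\sigma\le7S,\ t\le t_2\}$ we redefine $w$. At points with $r\ge R/(8S)$ and $t\ge\phi(R/r,x)$, we use the solution just constructed. Elsewhere we keep the old solution. Since $|\varphi|\le B^Cs^{1/2}$, this covers the whole region. By Lemma 3.1, the result is a conservative solution there.

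For $S/2\le s\le8S$, the quantities $q-1$ and $\varphi/s$ are small. So in this range the change of variables $(s,x)\mapsto(t,x)$ is a diffeomorphism to which Lemma 2.1 applies. Using (a) and (2.3) for the old solution, we conclude that $w$ is smooth in the layer $S\le\sigma\le7S$, $t_1\le t\le t_2$, and that
$$w\in r^{-1}S^{1/2}\mathcal G\quad\text{in this layer.}\tag{4.3}$$

### (D) The interior

Let $\chi=\chi_0(\sigma/S)$ be a cutoff which vanishes for $\sigma\le S$ and equals $1$ for $\sigma\ge2S$. Set $F=\mathcal N(\chi w)$ for $\sigma\le7S$, and $F=0$ elsewhere. Then $F$ is supported in $S\le\sigma\le2S$. The part of $F$ which is linear in $w$ is
$$[\Box,\chi]w=\frac2S\,\chi_0'(\sigma/S)\Big(\partial_t+\partial_r+\frac{d-1}{2r}\Big)w .$$
By (4.3), it lies in $S^{-1/2}r^{-2}\mathcal G$. The nonlinear terms lie in $S^{-1}r^{-2}\mathcal G$. At time $t$ the support of $F$ has volume at most $CSt^2$. Hence $\|F\|_{\rho_0}\le B^C/t$ for some $\rho_0=B^{-C}$.

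Solve $\mathcal N(\tilde w)=F$ with the Cauchy data of $\chi w^\flat$ at $t=t_1$. Near $t=t_1$ the function $\chi w^\flat$ solves this equation, so its time derivatives at $t_1$ agree with those of $\tilde w$. By (a) and (2.2), $\mathcal E_{\rho_0}(t_1)\le B^C$.

Since $\log t_2\le B$, we have $E\le B^C\ll\rho_0^3S^{1/2}/\ell$ in Lemma 2.2. Therefore $\tilde w$ exists on $[t_1,t_2]$, and
$$\|\partial Z^I\tilde w\|_{L^2}\le B^{C(|I|+1)}|I|!^2 .\tag{4.4}$$

The functions $\tilde w$ and $\chi w$ are smooth and solve the same Cauchy problem in the region
$$t_1\le t\le t_2,\qquad\sigma\le7S-SB^{-1}\log t .$$
Its lateral boundary lies in $6S\le\sigma\le7S$ and moves outward with speed $1+S/(Bt)$. By (4.3), this exceeds the wave speed $1+O(B^CS^{1/2}/t)$. The classical uniqueness theorem therefore gives $\tilde w=w$ for $2S\le\sigma\le6S$.

We now redefine $w=\tilde w$ for $t\ge t_1$ and $\sigma\ge2S$. This gives a conservative solution for all $t\le t_2$. It agrees with the old one for $t\le t_1$.

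### (E) Completion of the induction

By (4.4), property (a) of $(\mathrm I_{k+1})$ holds with $w^\flat=\tilde w$, provided that $N_0$ is large.

On the part $s\le5S$ of $\mathcal H_{k+1}$ we keep the representation from (C). On the part $s\ge4S$ we apply (A) to $\tilde w$. There we prescribe the function $\varphi$ from (C), multiplied by a cutoff in $s/S$ which equals $1$ for $s\le5S$ and $0$ for $s\ge6S$. Condition (4.1) holds because $B^Cs^{1/2}\ll s$.

The two representations agree for $4S\le s\le5S$, by uniqueness for the eikonal equation. All bounds are of class $\mathcal G(B^C)\subset\mathcal G(B_{k+1})$. This proves (b), and hence $(\mathrm I_{k+1})$.

### (F) Conclusion

Step $k$ does not change the solution before the time $R_k/(20S_k)$, which tends to infinity. So we obtain a global conservative solution.

The successive solutions of (1.5) join smoothly on
$$\mathcal W=\bigcup_k\{rs>R_k,\ 0<s<5S_k\}.$$
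Near the boundary of $\mathcal W$ we have $q\neq0$, and outside its image the solution is smooth. Lemma 3.1 gives the Hölder regularity, assertion (2) of Theorem 1.1, and assertions (1) and (2) of Theorem 1.2. Since the support is bounded at each time, the local energy law implies that the total energy is constant for almost every $t$.

At the first step, $|w|\le C\varepsilon t^{-1/2}$. The values defined at step $k$ satisfy $|w|\le B_k^Ct^{-1/2}\le S_kt^{-1/2}$, and they are used only for $t\ge S_k^{39}/20$. This gives $|w|\le C\varepsilon t^{-1/3}$ and completes the proof of Theorem 1.1(1).

Since $B_k^C\le\lambda$ at step $k$, (3.4) gives throughout $\mathcal W$
$$|\partial_\tau P|\le\lambda^{-2},\qquad|4\partial_\tau q-n'(0)P|\le\lambda^{-1}.\tag{4.5}$$
Integration in $\tau$ proves Theorem 1.2(3).

It remains to prove Theorem 1.1(3). Let $w_L$ be the free wave with data $(u_0,u_1)$, and let $F_0(\sigma,\omega)$ be its radiation field. Then $r\partial_tw_L\to\partial_\sigma F_0$, and $F_0$ is supported in $2\le\sigma\le4$. It is not identically zero unless the data vanish [14, §6.2]. Hence $n'(0)\partial_\sigma F_0<0$ at some point $(s_0,\omega_0)$.

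By (4.2) and (2.2), $\|Z^I\Box w\|_{L^2}\le C\varepsilon^2/t$ for $|I|\le2$ during the first step. The energy inequality and (2.2) then give
$$r|\partial(w-\varepsilon w_L)|\le C\varepsilon^2\log R_1=o(\varepsilon).$$
So at the point of $\mathcal H_1$ with coordinates $(s_0,\omega_0)$ we have $P=\varepsilon\partial_\sigma F_0+o(\varepsilon)$. By (4.5), the later change of $P$ is $O(S_1^{-4})=o(\varepsilon)$.

Thus $n'(0)P_\infty(s_0,\omega_0)<0$, and $q(s_0,r\omega_0)\to-\infty$. On the other hand, $q(2,r\omega_0)=1$. So $q(\cdot,r\omega_0)$ has a zero for every large $r$. This completes the proof of Theorems 1.1 and 1.2. ∎

## §5. Proof of Theorem 1.3

Let $d=2$. We perform one step of the construction in §4. Fix $N$ large, and define $B$, $S=B^N$ and $R=S^{40}$ by the condition $R=\varepsilon^{-2}/B$. Then $B$ is a fixed positive power of $1/\varepsilon$. Put
$$t_1=R/(20S),\qquad t_2=B^2R=\varepsilon^{-2}B,\qquad m=\varepsilon r^{1/2}.$$
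For $r\le t_2$ we have $m\le B^{1/2}$.

Since $\varepsilon R^{1/2}=B^{-1/2}$ is small, Lemma 2.2 gives a smooth solution satisfying (4.2) for $t\le2R$. By (2.3), $rw\in m\sigma^{1/2}\mathcal G$. On $\mathcal H$ the factor $m$ is small. So §4(A), with $\varphi=0$, gives data satisfying
$$P,\ q-1\in ms^{-1/2}\mathcal G,\qquad\psi,\ \varphi,\ V,\ \eta\in ms^{1/2}\mathcal G .\tag{5.1}$$

Proposition 3.2 continues the solution to a region containing $\{rs\ge R,\ s\le8S,\ r\le t_2\}$. The first relation in (3.4) now reads
$$\partial_\tau(r^{-1/2}P)\in r^{-1/2}\lambda^{-3}\mathcal G .$$
In this region $\lambda\ge S^2$ and $r^{-1/2}\le\varepsilon(8SB)^{1/2}$. Hence the change of $r^{-1/2}P$ lies in $\varepsilon S^{-5}\mathcal G$. The error term for $q$ in (3.4) integrates to an element of $S^{-4}\mathcal G$. Both errors are compatible with (5.1), so the integrations of §4(C) show that (5.1) holds throughout the region.

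In the layer $S\le\sigma\le7S$ we thus have $w\in mr^{-1}S^{1/2}\mathcal G$. The source in §4(D) lies in $mS^{-1/2}r^{-2}\mathcal G$, and its support at time $t$ has area at most $CSt$. Therefore $\|F\|_{\rho_0}\le\varepsilon B^C/t$. Together with (4.2), this gives $E\le\varepsilon B^C$, and so
$$E\rho_0^{-3}S^{-1/2}t_2^{1/2}\le B^CS^{-1/2}\ll1 .$$
Lemma 2.2 applies on $[t_1,t_2]$, and the uniqueness argument of §4(D) is unchanged. We obtain a conservative solution up to time $t_2=\varepsilon^{-2}B$. Its regularity follows from Lemma 3.1.

Finally, suppose that the data are nontrivial. The radiation field $F_0=\lim r^{1/2}w_L$ is not identically zero, and it tends to zero as $|\sigma|\to\infty$ [14, §6.2]. So $n'(0)\partial_\sigma F_0<0$ at some point $(s_0,\omega_0)$.

For $t\le2R$ and $|I|\le2$ we have $\|Z^I\Box w\|_{L^2}\le C\varepsilon^2t^{-1/2}$. As in §4(F), it follows that $r^{-1/2}P=\varepsilon(\partial_\sigma F_0+o(1))$ at $(s_0,\omega_0)$. This holds first on $\mathcal H$, and then for all larger $r\le t_2$. By (3.4),
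$$q(s_0,r\omega_0)=1+o(1)+\tfrac12n'(0)\,\varepsilon r^{1/2}\big(\partial_\sigma F_0(s_0,\omega_0)+o(1)\big).$$
Hence $q$ vanishes at some $r\le C\varepsilon^{-2}$. This proves Theorem 1.3. ∎
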